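\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\bA{\mathbb{A}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\sD{\mathscr{D}}
\newcommand\sE{\mathscr{E}}
\newcommand\sG{\mathscr{G}}
\newcommand\sH{\mathscr{H}}
\newcommand\sL{\mathscr{L}}
\newcommand\sM{\mathscr{M}}
\newcommand\sN{\mathscr{N}}
\newcommand\sU{\mathscr{U}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}
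\DeclareMathOperator{\tr}{tr}
\newcommand\vol{\mathrm{vol}}
\newcommand\SU{\mathrm{SU}}
\newcommand\U{\mathrm{U}}

\begin{document}

\title[Monopoles with Arbitrary Symmetry Breaking]{Optimal {\L}ojasiewicz--Simon Inequalities and Monopoles with Arbitrary Symmetry Breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite-energy solution of the Bogomolny equation on $\RR^3$ is asymptotic to a Dirac monopole, with optimal error $O(r^{-2})$, for any compact connected gauge group and any pattern of symmetry breaking. This extends a theorem of Jaffe and Taubes (1980) for $\SU(2)$ and shows that the boundary conditions customarily imposed in higher rank follow from finiteness of the energy. We also prove quadratic decay and existence of a limit at infinity for all finite-energy solutions of the second-order Yang--Mills--Higgs equations. Finally, we remove the hypothesis of generic holonomy from the description by Cherkis, Larra\'in-Hubach, and Stern (2021) of the asymptotic form of instantons on multi-Taub--NUT spaces. The rate of convergence comes from the Morse--Bott property of a function on pairs over the two-sphere and the resulting {\L}ojasiewicz--Simon inequality, for which we find the sharp constant.
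\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The study of magnetic monopoles on $\RR^3$ by spectral curves, Nahm's equations, or rational maps starts from an asymptotic formula for the Higgs field,
\[
\Phi\sim\mu-\frac{\kappa}{2r},\qquad r=|x|\to\infty,
\]
in which the \emph{mass} $\mu$ and the \emph{charge} $\kappa$ are commuting elements of the Lie algebra and $\kappa$ is quantized \cite{GNO}. For the gauge group $\SU(2)$, Jaffe and Taubes \cite[Chapter IV]{JT} derived the behavior at infinity from finiteness of the energy. The same implication has long been conjectured for groups of higher rank. In its absence, versions of the formula are imposed as boundary conditions, for example in \cite{CN, HM, Jarvis, Mendizabal, MS}.

In this article we prove the conjecture (Theorem \ref{thm:monopole}). The difficult case is that of \emph{non-maximal symmetry breaking}, where the centralizer $H$ of $\mu$ is not abelian. The equation then stays nonlinear at infinity. It also becomes scale invariant there, while the energy is not, so that even the bound $|F_A|=O(r^{-2})$ is in question. Our method applies in addition to non-minimal critical points of the energy (Theorem \ref{thm:YMH}) and to instantons on asymptotically locally flat (ALF) spaces (Theorem \ref{thm:ALF}).

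The method comes from Feehan's article \cite{Feehan}. He shows that a Morse--Bott function obeys the {\L}ojasiewicz--Simon gradient inequality with exponent $1/2$ \cite[Theorem 2]{Feehan}. For Yang--Mills energies he also gives a direct argument \cite[Sections 4.1 and 4.2]{Feehan}: isolate the displacement normal to the critical set, on which the linearized equation is coercive, pair the gradient with that displacement, and absorb the quadratic terms. We use these ideas at two scales. At unit scale, the direct argument shows that the components of the fields orthogonal to the Lie algebra of $H$ decay exponentially. In the variable $\log r$, what remains is a gradient flow on pairs over $S^2$. We show that its potential is Morse--Bott (Theorem \ref{thm:LS}), and the sharp constant in the gradient inequality yields the sharp rate of decay.

\subsection{Asymptotics of finite-energy monopoles}
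Let $G$ be a compact connected Lie group with an invariant inner product on its Lie algebra $\fg$. Let $X=\{x\in\RR^3:r\ge R_0\}$, where $R_0>0$, and let $P$ be a principal $G$-bundle over $X$. A \emph{pair} $(A,\Phi)$ consists of a smooth connection on $P$ and a smooth section of $\ad P$. Its energy is
\[
\sE(A,\Phi):=\frac12\int_X\left(|F_A|^2+|d_A\Phi|^2\right)dx,
\]
and it is a \emph{monopole} if it solves the Bogomolny equation
\begin{equation}\label{eq:Bog}
F_A=*d_A\Phi.
\end{equation}

Call $\kappa\in\fg$ \emph{integral} if $\exp(2\pi\kappa)=1$. The homomorphism $e^{is}\mapsto\exp(s\kappa)$ then associates to the Hopf bundle and its homogeneous connection a $G$-bundle $P_\kappa\to S^2$ and a connection $B_\kappa$ with curvature $\frac12\kappa\,\vol_{S^2}$. The parallel sections of $\ad P_\kappa$ are the elements of $\fg$ that commute with $\kappa$. We use the same symbols for the radial pullbacks to $X$. If $[\mu,\kappa]=0$, then $(B_\kappa,\mu-\kappa/2r)$ solves \eqref{eq:Bog}. It is the \emph{Dirac monopole} of mass $\mu$ and charge $\kappa$.

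\begin{mainthm}[Asymptotics of finite-energy monopoles with arbitrary symmetry breaking]\label{thm:monopole}
Let $G$ be a compact connected Lie group and $(A,\Phi)$ be a monopole over $X$ with finite energy. Then there are commuting elements $\mu,\kappa\in\fg$, with $\kappa$ integral, and an isomorphism $P\cong P_\kappa$ outside a ball, under which
\[
A=B_\kappa+b\quad\text{and}\quad\Phi=\mu-\frac{\kappa}{2r}+\varphi,
\]
where
\begin{equation}\label{eq:main}
|\nabla_{B_\kappa}^kb|+|\nabla_{B_\kappa}^k\varphi|\le C_kr^{-2-k},\quad\text{for all }k\ge0.
\end{equation}
Moreover, $[\mu,\varphi]=0$ and $[\mu,b]$ decays exponentially. The elements $\mu,\kappa$ are unique up to simultaneous conjugation.
\end{mainthm}

\begin{maincor}[Equivalence of finite energy and the standard boundary conditions]\label{cor:energy}
A monopole on $\RR^3$ has finite energy if and only if there are commuting $\mu,\kappa\in\fg$, with $\kappa$ integral, and an isomorphism $P\cong P_\kappa$ outside a ball under which
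\[
\Phi=\mu-\frac{\kappa}{2r}+O(r^{-2})\quad\text{and}\quad d_A\Phi=\frac{\kappa}{2r^2}\,dr+O(r^{-3}).
\]
Its energy over $\RR^3$ is then $2\pi\langle\mu,\kappa\rangle$.
\end{maincor}

Both results are proved in Section \ref{sec:proofs}.

\begin{rmk}[Optimality of the error term]
For the Dirac monopole with $\mu=0$ and center $x_0\ne0$, one has $|\Phi|=|\kappa|/(2|x-x_0|)$. The expansion of this function contains a term of order $r^{-2}$, so the exponent in \eqref{eq:main} cannot be improved.
\end{rmk}

\begin{rmk}[Previous results]
Besides \cite{JT}, we mention the extension of the $\SU(2)$ theory to asymptotically conical three-manifolds by Fadel \cite{Fadel}. The closest result in higher rank is that of Cherkis, Larra\'in-Hubach, and Stern \cite{CLS}, discussed in Remark \ref{rmk:CLS}, whose hypothesis corresponds to maximal symmetry breaking. We know of no earlier derivation of the asymptotic formula from finite energy when $H$ is not abelian. For the different problem of an isolated singular point, Mochizuki and Yoshino \cite{MY} characterize singularities of Dirac type by the bound $|\Phi|=O(1/r)$. An analogous bound is the first step in our Section \ref{sec:massless}.
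\end{rmk}

\subsection{Quadratic decay for solutions of the Yang--Mills--Higgs equations}
The critical points of $\sE$, among which are the monopoles, are the solutions of
\begin{equation}\label{eq:YMH}
d_A^*F_A+[\Phi,d_A\Phi]=0,\qquad d_A^*d_A\Phi=0.
\end{equation}

\begin{mainthm}[Decay and limit at infinity for Yang--Mills--Higgs pairs]\label{thm:YMH}
Let $G$ be a compact connected Lie group and $(A,\Phi)$ be a solution of \eqref{eq:YMH} over $X$ with finite energy. Then
\[
|\nabla_A^kF_A|+|\nabla_A^{k+1}\Phi|\le C_kr^{-2-k},\quad\text{for all }k\ge0.
\]
Furthermore, there are commuting $\mu,\nu,\kappa\in\fg$, with $\kappa$ integral, and isomorphisms $P|_{\{r=R\}}\cong P_\kappa$ for large $R$, under which the restrictions of $(A,R(\Phi-\mu))$ to the spheres $\{r=R\}$ converge to $(B_\kappa,-\nu)$ in $C^\infty(S^2)$ as $R\to\infty$.
\end{mainthm}

The proof is in Section \ref{sec:proofs}. For solutions that are not monopoles, we claim no rate in the last assertion.

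\subsection{Instantons on ALF ends with arbitrary asymptotic holonomy}
Let $V>0$ be a harmonic function on $X$ with limit $\ell>0$ at infinity. Let $\pi:Y\to X$ be a principal circle bundle, with generator $\partial_\theta$ of period $2\pi$ and a connection form $\eta$ such that $\eta(\partial_\theta)=1$ and $d\eta=-{*dV}$. The Gibbons--Hawking metric $V\,dx^2+V^{-1}\eta^2$ on $Y$ is hyperk\"ahler, with K\"ahler forms $\omega_i=dx^i\wedge\eta-V{*dx^i}$. The ends of $\RR^3\times S^1$ and of all multi-Taub--NUT spaces have this form. A connection $\bA$ over $Y$ is an \emph{instanton} if $F_\bA\wedge\omega_i=0$ for $i=1,2,3$.

A two-form $\beta+\alpha\wedge\eta$, with $\alpha$ and $\beta$ horizontal, has zero product with each $\omega_i$ exactly when $\beta=V{*\alpha}$. For an invariant connection $\pi^*A+\Theta\eta$ one has $\alpha=d_A\Theta$ and $\beta=F_A-\Theta\,{*dV}$, so that
\begin{equation}\label{eq:Kronheimer}
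\beta-V{*\alpha}=F_A-*d_A(V\Theta).
\end{equation}
This is Kronheimer's correspondence between invariant instantons and monopoles \cite{Kronheimer}. In particular, each Dirac monopole defines an abelian instanton
\[
\bA_{\mu,\kappa}:=\pi^*B_\kappa+V^{-1}\left(\mu-\frac{\kappa}{2r}\right)\eta.
\]

\begin{mainthm}[Asymptotics of instantons without a genericity hypothesis]\label{thm:ALF}
Let $\bA$ be a smooth instanton on a principal $\U(n)$-bundle over $Y$, with $F_\bA\in L^2$. Then there are commuting $\mu,\kappa\in\mathfrak u(n)$, with $\kappa$ integral, and an isomorphism of the bundle with $\pi^*P_\kappa$ outside a compact set, under which
\[
|\bA-\bA_{\mu,\kappa}|\le Cr^{-2}\quad\text{and}\quad|F_\bA-F_{\bA_{\mu,\kappa}}|\le Cr^{-3}.
\]
In particular, $|F_\bA|=O(r^{-2})$ and $\bA$ is asymptotic to a sum of $\U(1)$ instantons.
\end{mainthm}

This is also proved in Section \ref{sec:proofs}.

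\begin{rmk}[Comparison with the theorem of Cherkis, Larra\'in-Hubach, and Stern]\label{rmk:CLS}
Quadratic curvature decay and an abelian asymptotic form are established in \cite{CLS} on multi-Taub--NUT spaces when the asymptotic holonomy is \emph{generic}, meaning that the limiting holonomy around the circle fibers has distinct eigenvalues. Theorem \ref{thm:ALF} allows arbitrary multiplicities, including trivial limiting holonomy.
\end{rmk}

\subsection{Optimal {\L}ojasiewicz--Simon inequalities and Morse--Bott properties near Dirac monopoles}
Let $H$ be a compact connected Lie group with Lie algebra $\fh$, and let $\star$ be the Hodge operator of the unit sphere. For a pair $z=(B,\psi)$ on a principal $H$-bundle over $S^2$, define
\[
\sL(z):=\int_{S^2}\left(\langle\psi,\star F_B\rangle+\frac12|\psi|^2\right)\vol_{S^2}.
\]
The $L^2$ gradient of $\sL$ is
\begin{equation}\label{eq:M}
\sM(z)=\left(-\star d_B\psi,\ \psi+\star F_B\right).
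\end{equation}
At a critical point, $\star F_B=-\psi$ is parallel, so $B$ is a Yang--Mills connection. Every Yang--Mills connection over $S^2$ is isomorphic to $B_\kappa$ for some integral $\kappa\in\fh$ \cite[Section 6]{AB}. Hence the critical points of $\sL$ are, up to isomorphism, the pairs $(B_\kappa,-\kappa/2)$.

\begin{mainthm}[Optimal {\L}ojasiewicz--Simon inequalities for $\sL$]\label{thm:LS}
Let $\kappa\in\fh$ be integral and $z_0=(B_\kappa,-\kappa/2)$. Then the kernel of the Hessian of $\sL$ at $z_0$ is the tangent space to the gauge orbit, and there are constants $C$ and $\sigma>0$ such that every pair $z$ with $\|z-z_0\|_{W^{2,2}}<\sigma$ obeys
\begin{align}
\label{eq:LS-distance}
\inf_u\|u(z)-z_0\|_{W^{1,2}}&\le C\|\sM(z)\|,\\
\label{eq:LS-gradient}
|\sL(z)-\sL(z_0)|^{1/2}&\le C\|\sM(z)\|,\\
\label{eq:LS-sharp}
\sL(z_0)-\sL(z)&\le\tfrac12\|\sM(z)\|^2+C\|\sM(z)\|^3.
\end{align}
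Here $\|\cdot\|$ is the $L^2$ norm and $u$ ranges over the gauge transformations.
\end{mainthm}

Section \ref{sec:LS} contains the proof. By \eqref{eq:LS-distance}, the critical set near $z_0$ is the gauge orbit, so $\sL$ is Morse--Bott at $z_0$ in the sense of \cite[Definition 1.2]{Feehan}.

\begin{rmk}[Origins of the method]
The use of gradient inequalities to study asymptotics on cylinders is due to Simon \cite{Simon} and was developed in gauge theory by Morgan, Mrowka, and Ruberman \cite{MMR}. The optimal inequalities for the Yang--Mills energy over surfaces in \cite[Proposition 7.2]{Rade} and \cite[Theorem 8]{Feehan} assume irreducibility, whereas the connections $B_\kappa$ all reduce to a torus. The Yang--Mills Hessian at $B_\kappa$ is studied in \cite{AB, BN}. The principle that fields become invariant at infinity up to exponentially small errors appears in \cite{JT, CLS} and, for doubly periodic instantons, in \cite{BJ, Mochizuki}.
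\end{rmk}

\subsection{Notation}
We write $F_{A+a}=F_A+d_Aa+\frac12[a\wedge a]$, let $*$ be the Euclidean Hodge operator on $\RR^3$, and set $\Delta=\sum_i\partial_i^2$. A section over $X$ or $Y$ is \emph{negligible} if it and each of its covariant derivatives are $O(r^{-N})$ for every $N$. The constants $C$ and $C_k$ may depend on the solution under consideration and may change from line to line. We increase $R_0$ when necessary without further comment.

\section{{\L}ojasiewicz--Simon inequalities over the two-sphere}\label{sec:LS}

We locate the spectrum of the Hessian of $\sL$ in Section \ref{subsec:Hessian} and deduce Theorem \ref{thm:LS} in Section \ref{subsec:LSproof}.

\subsection{The Hessian at a Dirac monopole}\label{subsec:Hessian}
In this section, write $d=d_{B_\kappa}$ and $K=\frac12\ad\kappa$. The endomorphism $K$ is parallel and skew-symmetric, its eigenvalues lie in $\frac i2\ZZ$, and $\star dd\xi=K\xi$ for sections $\xi$ of $\ad P_\kappa$. On one-forms, $J:=\star K$ is parallel and symmetric, and $J^2=-K^2$. Its eigenvalues therefore lie in $\frac12\ZZ$.

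For $v=(b,\chi)$, formula \eqref{eq:M} gives $\sM(z_0+v)=\sH v+q(v)$, where
\[
\sH v=(-\star d\chi-Jb,\ \chi+\star db),\qquad q(v)=\left(-\star[b,\chi],\ \tfrac12\star[b\wedge b]\right).
\]
The infinitesimal gauge action and its adjoint are
\[
\sG\xi=(d\xi,-K\xi),\qquad\sG^*v=d^*b+K\chi,
\]
and $\sH\sG=0$. The self-adjoint operator
\begin{equation}\label{eq:D}
\sD(v,\xi):=(\sH v+\sG\xi,\ \sG^*v)
\end{equation}
has the principal symbol of $d+d^*$, so it is elliptic. It preserves both $\Ker\sG^*\oplus0$ and the orthogonal complement of that subspace. Consequently $\sH$ has discrete spectrum on $\Ker\sG^*$, with an orthonormal basis of smooth eigenvectors, and
\begin{equation}\label{eq:elliptic}
\|v\|_{W^{1,2}}\le C(\|\sH v\|+\|v\|),\quad\text{for }v\in\Ker\sG^*.
\end{equation}

\begin{lem}[Spectral gap]\label{lem:gap}
The restriction of $\sH$ to $\Ker\sG^*$ has no eigenvalue in $(-1,0]$.
\end{lem}

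\begin{proof}
Suppose that $\sH(b,\chi)=\lambda(b,\chi)$ and $\sG^*(b,\chi)=0$, with $\lambda\in(-1,0]$. Then
\begin{equation}\label{eq:eigen}
\star d\chi=-(\lambda+J)b,\qquad\star db=(\lambda-1)\chi,\qquad d^*b=-K\chi.
\end{equation}
The first equation is equivalent to $d\chi=\lambda\star b-Kb$. Hence
\[
dd^*b=-Kd\chi=-(\lambda J+J^2)b,\qquad d^*db=-(\lambda-1)\star d\chi=(\lambda-1)(\lambda+J)b.
\]
The Weitzenb\"ock formula on the unit sphere reads $dd^*+d^*d=\nabla^*\nabla+1+J$, and so
\[
\nabla^*\nabla b+(1+J)^2b=\lambda(\lambda-1)b.
\]
Since $J$ is parallel, this equation holds for the component $b_s$ of $b$ in each eigenbundle $\{J=s\}$. Note that $\lambda(\lambda-1)<2$. If $s\ge\frac12$, then $(1+s)^2\ge\frac94$ and so $b_s=0$. The component $b_0$ takes values in $\Ker K$, which is a flat and hence trivial bundle. There the operator on the left is the Hodge Laplacian on one-forms, whose first eigenvalue is $2$. Thus $b_0=0$ as well.

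Only components with $s<0$ remain, so $(Jb,b)\le0$. By \eqref{eq:eigen} and because $\lambda\le0$,
\[
-\|K\chi\|^2=(d^*b,K\chi)=(b,Kd\chi)=\lambda(Jb,b)+\|Kb\|^2\ge\|Kb\|^2.
\]
Therefore $Kb=0$, which with $b_0=0$ gives $b=0$. The second equation in \eqref{eq:eigen} now gives $\chi=0$.
\end{proof}

\begin{rmk}[Sharpness of the constant in \eqref{eq:LS-sharp}]
Let $\chi$ be a linear function on $S^2$ times an element of $\fh$ commuting with $\kappa$, and let $v=(\star d\chi,\chi)$. Then $\sH v=-v$ and $q(v)=0$, so $\sL(z_0)-\sL(z_0+v)=\frac12\|\sM(z_0+v)\|^2$. These are the dipole modes.
\end{rmk}

\subsection{The distance and gradient inequalities}\label{subsec:LSproof}

\begin{proof}[Proof of Theorem \ref{thm:LS}]
Lemma \ref{lem:gap} shows that $\Ker\sH=\Ran\sG$. The operator $\sG^*\sG=d^*d-K^2$ is an isomorphism from $W^{3,2}\cap(\Ker\sG)^\perp$ to $W^{1,2}\cap(\Ker\sG)^\perp$. By the Implicit Function Theorem, $z$ is therefore gauge equivalent, for small $\sigma$, to $z_0+v$ with $\sG^*v=0$ and $\|v\|_{W^{2,2}}\le C\sigma$. Since $\sL$ and $\|\sM\|$ are gauge invariant, we may assume that $z=z_0+v$.

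The embedding $W^{1,2}\subset L^4$ gives $\|q(v)\|\le C\|v\|_{W^{1,2}}^2$. By \eqref{eq:elliptic} and Lemma \ref{lem:gap},
\[
\|v\|_{W^{1,2}}\le C\|\sH v\|\le C\|\sM(z)\|+C\sigma\|v\|_{W^{1,2}}.
\]
For small $\sigma$ the last term can be absorbed. This proves \eqref{eq:LS-distance} and shows that
\[
\|\sH v\|\le\|\sM(z)\|+C\|\sM(z)\|^2.
\]
Integrating the gradient along the segment from $z_0$ to $z$ gives
\[
\sL(z)-\sL(z_0)=\tfrac12(\sH v,v)+\tfrac13(q(v),v),
\]
and the last term is $O(\|\sM(z)\|^3)$. As $\|\sM(z)\|\le C\sigma$, we obtain \eqref{eq:LS-gradient}. Finally, each eigenvalue of $\sH$ on $\Ker\sG^*$ obeys $-\lambda\le\lambda^2$, by Lemma \ref{lem:gap}. Thus $-(\sH v,v)\le\|\sH v\|^2$, and \eqref{eq:LS-sharp} follows.
\end{proof}

\section{Exponential decay of the massive components}\label{sec:massive}

A pair $(A,\Phi)$ solves \eqref{eq:YMH} if and only if $A+\Phi\,d\theta$ is a Yang--Mills connection over $X\times S^1$, which is the space $Y$ with $V=1$. We can thus treat pairs and instantons together. In Section \ref{subsec:normal} we put both into a common form, and in Section \ref{subsec:massive} we reduce the structure group at infinity.

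\subsection{A normal form at infinity}\label{subsec:normal}
We rely on two standard facts. The first is Uhlenbeck's regularity theorem \cite[Theorem 3.5]{UhlRem}, combined with elliptic estimates in Coulomb gauge \cite[Chapter 9]{Wehrheim}: if a Yang--Mills connection has small enough action on a small geodesic ball in a four-manifold of bounded geometry, then each covariant derivative of its curvature obeys a uniform bound on the ball of half the radius. Since $Y$ has bounded geometry, a Yang--Mills connection with finite action over $Y$ has all covariant derivatives of its curvature bounded outside a compact set.

The second fact is that a Lipschitz function $f$ on $X$ with $df\in L^2$ has a limit at infinity. Indeed, by the Sobolev inequality $f-c\in L^6$ for some constant $c$, and a Lipschitz function in $L^6$ tends to zero.

\begin{defn}[Normal form]\label{defn:normal}
Let $P$ be a principal $G$-bundle over $X$. A connection $\bA$ on $\pi^*P$ is in \emph{normal form} if
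\[
\bA=\pi^*A+\Theta\eta+a_1,
\]
where $(A,\Theta)$ is a pair on $P$, the one-form $a_1$ obeys $a_1(\partial_\theta)=0$ and has average zero under the circle action, and the following hold:
\begin{enumerate}
\item[(a)] Over the unit balls in $X$, there are trivializations of $P$ in which $A$, $\Theta$, and $a_1$ are bounded in $C^k$, for every $k$, independently of the ball.
\item[(b)] There is $\Theta_\infty\in\fg$ such that $\ad\Theta_\infty$ has operator norm less than one and $\dist(\Theta(x),\Ad_G\Theta_\infty)\to0$ as $r\to\infty$.
\end{enumerate}
\end{defn}

\begin{lem}[Existence of a normal form]\label{lem:normal}
\mbox{}
\begin{enumerate}
\item If $(A,\Phi)$ is a finite-energy solution of \eqref{eq:YMH}, then after a dilation of $\RR^3$ the connection $A+\Phi\,d\theta$ is in normal form, with $\Theta=\Phi$ and $a_1=0$.
\item Every Yang--Mills $\U(n)$-connection over $Y$ with finite action is isomorphic, outside a compact set, to one in normal form.
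\end{enumerate}
\end{lem}

\begin{proof}
(1) By the first fact, all covariant derivatives of $F_A$ and $d_A\Phi$ are bounded. The map that sends an element of $\fg$ to its conjugate in a fixed closed Weyl chamber is $1$-Lipschitz. Its composition with $\Phi$ thus has derivative bounded by $|d_A\Phi|\in L^2\cap L^\infty$, and so has a limit $\mu$. In particular, $\Phi$ is bounded, and trivializations by radial parallel transport give (a). The dilation $(A,\Phi)\mapsto(\delta^*A,\lambda\,\delta^*\Phi)$, where $\delta(x)=\lambda x$, preserves \eqref{eq:Bog} and \eqref{eq:YMH} and replaces $\mu$ by $\lambda\mu$. For small $\lambda$, this gives (b).

(2) Let $E$ be the associated Hermitian vector bundle. Over the preimage of a unit ball, trivialize $E$ along the central fiber so that the connection form is constant and bounded, and extend by radial parallel transport. By the first fact, $\bA$ has uniform $C^k$ bounds in these trivializations.

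Let $h(y)\in\U(E_y)$ be the holonomy around the fiber through $y$. It is parallel along the fibers, and $|\nabla h|$ is bounded by a constant times the integral of $|F_\bA|$ over the fiber. The functions $\tr h^j$ therefore descend to $X$ and have derivatives in $L^2\cap L^\infty$, so they have limits. Hence the eigenvalues of $h$ converge. Choose $c\in\RR$ such that $e^{-2\pi ic}$ is not a limiting eigenvalue. For large $r$, let $\Theta$ be the skew-Hermitian endomorphism with $e^{-2\pi\Theta}=h$ and spectrum in $i(c,c+1)$. Its eigenvalues converge to points of that open interval, which gives (b).

Since $\Theta$ is parallel along the fibers, $\nabla_{\partial_\theta}-\Theta$ has trivial holonomy around each of them. Its parallel sections identify $E$ with the pullback of a bundle over $X$, to which $\Theta$ descends, and then $\nabla_{\partial_\theta}=\partial_\theta+\Theta$. Define $\pi^*A$ to be the average of $\bA-\Theta\eta$ under the circle action, and let $a_1$ be the remainder. Taking holonomy, taking the logarithm, parallel transport, and averaging all preserve uniform $C^k$ bounds, so (a) holds.
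\end{proof}

\subsection{Reduction to the centralizer of the mass}\label{subsec:massive}
Let $\bA$ be in normal form and let $H$ be the centralizer of $\Theta_\infty$ in $G$, a compact connected group. For large $r$, let $\hat\Theta(x)$ be the point of the orbit $\Ad_G\Theta_\infty$ nearest to $\Theta(x)$. The section $\hat\Theta$ defines a reduction $P_H$ of $P$ to $H$, on which it is the constant central element $\Theta_\infty$. The normal space to an adjoint orbit at a point is the centralizer of that point, so $\Theta$ is a section of $\ad P_H$.

Write $A=\bar A+a_0$, where $\bar A$ is a connection on $P_H$ and $a_0$ takes values in $(\ad P_H)^\perp$, and set
\[
\bar\bA:=\pi^*\bar A+\Theta\eta,\qquad a:=\bA-\bar\bA=a_0+a_1.
\]
Because $\hat\Theta$ is a smooth function of $\Theta$ and $a_0$ is determined by $d_A\hat\Theta=[a_0,\hat\Theta]$, the uniform $C^k$ bounds in Definition \ref{defn:normal} extend to $\hat\Theta$, $\bar A$, and $a$.

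\begin{prop}[Exponential decay of the normal displacement]\label{prop:massive}
If $\bA$ is a Yang--Mills connection with finite action in normal form, then $a$ and each of its derivatives decay exponentially.
\end{prop}

\begin{proof}
Write $F=F_\bA$, $\bar F=F_{\bar\bA}$, and $\bar d=d_{\bar\bA}$, so that
\[
F=\bar F+\bar da+\tfrac12[a\wedge a].
\]
Let $\Pi$ be the operator on $\ad P$-valued forms over $Y$ that averages under the circle action and then projects to $\ad P_H$. It is an orthogonal projection in $L^2$ of each fiber. It commutes with $\bar d$ and with multiplication by functions on $X$, and $\Pi\bar F=\bar F$ while $\Pi a=0$.

\emph{Coercivity.} Since $a(\partial_\theta)=0$, we have
\[
\iota_{\partial_\theta}\bar da=(\partial_\theta+\ad\Theta)a.
\]
On the $j$-th Fourier mode the operator on the right is $ij+\ad\Theta$. For large $r$ it has a uniformly bounded inverse when $j\ne0$, because $\|\ad\Theta_\infty\|<1$. The same is true for $j=0$ on $(\ad P_H)^\perp$, because $\ad\Theta_\infty$ is invertible on $\fh^\perp$. Thus, for $x$ outside a ball,
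\begin{equation}\label{eq:coercive}
\int_{\pi^{-1}(x)}|a|^2\le C\int_{\pi^{-1}(x)}|\iota_{\partial_\theta}\bar da|^2.
\end{equation}
Also $\iota_{\partial_\theta}\bar da=(1-\Pi)\iota_{\partial_\theta}F$, so $a\in L^2(Y)$. The functions $|a|$ and $|F|$ are Lipschitz and square integrable, so they tend to zero at infinity.

\emph{Pairing the gradient with the displacement.} Let $\zeta$ be a smooth function with compact support in the interior of $X$. The Yang--Mills equation gives $(F,d_\bA(\zeta^2a))=0$, where
\[
d_\bA(\zeta^2a)=\bar d(\zeta^2a)+\zeta^2[a\wedge a].
\]
The properties of $\Pi$ give $(\bar F,\bar d(\zeta^2a))=0$. Therefore
\[
0=\left(\bar da+\tfrac12[a\wedge a],\ \zeta^2\bar da+2\zeta\,d\zeta\wedge a\right)+\left(F,\zeta^2[a\wedge a]\right).
\]
By the Cauchy--Schwarz inequality,
\[
\int_Y\zeta^2|\bar da|^2\le C\int_Y\left(|d\zeta|^2+\zeta^2|a|^2+\zeta^2|F|\right)|a|^2.
\]
If $\zeta$ is supported outside a large enough ball, then \eqref{eq:coercive} allows us to absorb the last two terms, and
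\begin{equation}\label{eq:Cacc}
\int_Y\zeta^2|a|^2\le C\int_Y|d\zeta|^2|a|^2.
\end{equation}

\emph{Decay.} As $a\in L^2$, inequality \eqref{eq:Cacc} extends to functions $\zeta$ equal to one near infinity. Take $\zeta=0$ for $r\le s$ and $\zeta=1$ for $r\ge s+1$. Then $I(s):=\int_{\{r\ge s\}}|a|^2$ obeys
\[
I(s+1)\le C\left(I(s)-I(s+1)\right)
\]
for large $s$, and so decays exponentially. Interpolation between this $L^2$ bound and the uniform $C^{k+1}$ bounds gives exponential decay in $C^k$ for every $k$.
\end{proof}

\section{Asymptotics of massless pairs}\label{sec:massless}

Proposition \ref{prop:massive} will reduce the main theorems to the study of the following objects, for which $H$ may be any compact connected Lie group.

\begin{defn}[Massless pair]
A pair $(A,\phi)$ on a principal $H$-bundle over $X$ is \emph{massless} if it has finite energy, $|\phi|\to0$ at infinity, and both $d_A^*F_A+[\phi,d_A\phi]$ and $d_A^*d_A\phi$ are negligible.
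\end{defn}

We prove quadratic decay in Section \ref{subsec:quadratic} and existence of a limit in Section \ref{subsec:limit}. In Section \ref{subsec:rate} we obtain the optimal rate for approximate monopoles.

\subsection{Quadratic decay}\label{subsec:quadratic}
Parallel transport along rays turns $A$ into a path of connections $B(t)$ on a fixed bundle over $S^2$, where $t=\log r$. Set $\psi=r\phi$ and $z(t)=(B(t),\psi(t))$. A dot denotes $\partial_t$, and $\|\cdot\|$ is the norm of $L^2(S^2)$. The energy in the region $r\ge R$ is
\begin{equation}\label{eq:energy}
\frac12\int_{\log R}^\infty e^{-t}\left(\|\dot B\|^2+\|F_B\|^2+\|\dot\psi-\psi\|^2+\|d_B\psi\|^2\right)dt.
\end{equation}
The functions $e^{-t}\|\dot\psi-\psi\|^2$ and $e^{-t}\|\dot\psi\|^2$ differ by a total derivative. Computing the Euler--Lagrange equations of \eqref{eq:energy}, we find that a massless pair obeys
\begin{equation}\label{eq:second}
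\ddot z-\dot z=\grad\sU(z)+\rho,\qquad\sU(z):=\tfrac12\|F_B\|^2+\tfrac12\|d_B\psi\|^2,
\end{equation}
where $\grad\sU(z)=(d_B^*F_B+[\psi,d_B\psi],\,d_B^*d_B\psi)$ and $\rho$ is negligible.

\begin{prop}[Quadratic decay for massless pairs]\label{prop:quadratic}
If $(A,\phi)$ is massless, then $\int^\infty\|\dot z\|^2\,dt<\infty$ and, for all $k\ge0$,
\begin{equation}\label{eq:quadratic}
|\nabla_A^k\phi|\le C_kr^{-1-k},\qquad|\nabla_A^kF_A|\le C_kr^{-2-k}.
\end{equation}
\end{prop}

\begin{proof}
\emph{The Higgs field.} Kato's inequality gives $\Delta|\phi|\ge-Cr^{-4}$ in the sense of distributions. Since $\Delta r^{-2}=2r^{-4}$, the function $|\phi|+Cr^{-2}$ is subharmonic. It tends to zero, so by the maximum principle it is $O(1/r)$. Thus $\psi$ is bounded, and finiteness of \eqref{eq:energy} gives
\begin{equation}\label{eq:weighted}
\int^\infty e^{-t}\|\dot z\|^2\,dt<\infty.
\end{equation}

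\emph{The energy.} Define
\[
\sN(t):=\sU(z(t))-\tfrac12\|\dot z(t)\|^2+\int_t^\infty\|\rho\|^2.
\]
By \eqref{eq:second},
\[
\dot\sN=-\|\dot z\|^2-(\rho,\dot z)-\|\rho\|^2\le-\tfrac34\|\dot z\|^2.
\]
Because $\sN\ge-\frac12\|\dot z\|^2$, it follows that $\dot\sN\le\frac32\sN$. If $\sN$ were negative at some time, we would have $\frac12\|\dot z\|^2\ge-\sN\ge ce^{3t/2}$ from then on, with $c>0$, contradicting \eqref{eq:weighted}. Hence $\sN$ is non-negative and non-increasing. Consequently $\int^\infty\|\dot z\|^2<\infty$ and $\sU(z)\le C+\frac12\|\dot z\|^2$. Substituting in \eqref{eq:energy} gives
\begin{equation}\label{eq:tail}
\int_{\{r\ge R\}}\left(|F_A|^2+|d_A\phi|^2\right)dx\le\frac CR.
\end{equation}

\emph{Pointwise bounds.} Rescale the ball with center $x$ and radius $|x|/2$ to unit size, scaling $\phi$ like a connection form. After rescaling, $\phi$ is bounded in $L^\infty$ and, by \eqref{eq:tail}, $F_A$ and $d_A\phi$ are bounded in $L^2$, uniformly in $x$. The left-hand sides of \eqref{eq:YMH} and all their covariant derivatives are uniformly bounded too.

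By H\"older's inequality, $\|F_A\|_{L^{3/2}}$ is as small as we wish on a concentric ball of small fixed radius. There, Uhlenbeck's theorem \cite[Theorems 1.3 and 2.1]{UhlLp} provides a Coulomb gauge in which the connection form $\alpha$ is bounded in $W^{1,2}$. Then $w=(\alpha,\phi)$ is bounded in $W^{1,2}\subset L^6$ and solves an elliptic system of the form
\[
\Delta w=w\cdot\nabla w+w\cdot w\cdot w+f,
\]
where $f$ has bounded covariant derivatives of all orders. The right-hand side is bounded in $L^{3/2}$. On successively smaller balls, $w$ is therefore bounded in $W^{2,3/2}$, then in $W^{2,p}$ for $p<3$, and then in $W^{2,p}$ for all finite $p$. Differentiating the system gives bounds in every $C^k$. Scaling back yields \eqref{eq:quadratic}.
\end{proof}

\subsection{The limit at infinity}\label{subsec:limit}
On the cylinder $[\log R_0,\infty)\times S^2$, the bounds \eqref{eq:quadratic} say that $\psi$, the curvature, and all their covariant derivatives are bounded. By Uhlenbeck compactness \cite{UhlLp, Wehrheim}, each sequence $t_i\to\infty$ has a subsequence along which $z(t_i)$ converges in $C^\infty(S^2)$ after gauge transformations. We call the resulting pairs \emph{limit points}.

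\begin{prop}[Uniqueness of the limit point]\label{prop:limit}
If $(A,\phi)$ is massless, then there are commuting $\nu,\kappa\in\fh$, with $\kappa$ integral, such that $z(t)\to(B_\kappa,-\nu)$ in $C^\infty(S^2)$ modulo gauge transformations.
\end{prop}

\begin{proof}
Since $\int^\infty\|\dot z\|^2<\infty$, interpolation with the uniform bounds shows that $\dot z$ and $\ddot z$ tend to zero. By \eqref{eq:second}, a limit point $(B,\psi)$ is a critical point of $\sU$. Thus $d_B\psi=0$ and then $d_B^*F_B=0$. So each limit point is isomorphic to $(B_\kappa,-\nu)$ for some commuting $\nu,\kappa$, with $\kappa$ integral.

For an invariant polynomial $p$ on $\fh$, set $n_p(t)=\int_{S^2}p(\psi(t))$. Then $n_p$ is bounded and $\dot n_p\to0$. The second component of \eqref{eq:second} and integration by parts give
\[
\ddot n_p-\dot n_p=\int_{S^2}\left(p''(\psi)(\dot\psi,\dot\psi)+p''(\psi)(d_B\psi,d_B\psi)\right)+O(e^{-t}).
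\]
Taking $p=|\cdot|^2$ shows that $\int^\infty\|d_B\psi\|^2<\infty$. Hence the right-hand side is integrable for every $p$. So $\dot n_p-n_p$ converges, and therefore $n_p$ converges.

Invariant polynomials separate adjoint orbits, so all limit points have conjugate elements $\nu$. Conjugate $\nu$ and $\kappa$ simultaneously into a fixed Cartan subalgebra. Then $\nu$ lies in one orbit of the Weyl group and $\kappa$ lies in a bounded subset of a lattice. There are thus only finitely many limit points up to gauge equivalence. They form the limit set of a continuous path with compact closure in the quotient space, metrized by the $L^2$ distance between gauge orbits. That set is connected, so it is a single point.
\end{proof}

\subsection{The optimal rate of convergence}\label{subsec:rate}

\begin{prop}[Convergence of approximate massless monopoles]\label{prop:rate}
Suppose that $(A,\phi)$ is massless and $F_A-*d_A\phi$ is negligible. Then there are an integral $\kappa\in\fh$ and an isomorphism of the $H$-bundle with $P_\kappa$, under which $b=A-B_\kappa$ and $\varphi=\phi+\kappa/2r$ obey \eqref{eq:main}.
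\end{prop}

\begin{proof}
We have
\[
F_A=F_B+dt\wedge\dot B,\qquad *d_A\phi=(\dot\psi-\psi)\vol_{S^2}-dt\wedge\star d_B\psi.
\]
By \eqref{eq:M}, the hypothesis becomes
\begin{equation}\label{eq:flow}
\dot z=\sM(z)+\rho,
\end{equation}
where $\rho$ now denotes a new negligible term. Set $m(t)=\|\sM(z(t))\|$. The functions $m$ and $\sL(z)$ are bounded, and
\[
\frac d{dt}\sL(z)=m^2+O(e^{-4t}).
\]
Hence $\sL(z(t))$ has a limit $L_\infty$, and
\[
I(t):=\int_t^\infty m^2=L_\infty-\sL(z(t))+O(e^{-4t}).
\]
Since $\dot z\to0$, also $m\to0$. By Proposition \ref{prop:limit}, $z(t)$ converges modulo gauge transformations. The limit is a critical point of $\sL$ with value $L_\infty$. For all large $t$ we may therefore apply \eqref{eq:LS-sharp}, which gives
\begin{equation}\label{eq:ODE}
I\le\tfrac12m^2+Cm^3+Ce^{-4t}.
\end{equation}

\emph{Decay in $L^2$.} We have $\dot I=-m^2$ and $m\to0$. So \eqref{eq:ODE} first yields $\dot I\le-\frac32I+Ce^{-4t}$ for large $t$, whence $I=O(e^{-3t/2})$. At times when $m^2\le2I$, we then have $m^3=O(e^{-9t/4})$, and \eqref{eq:ODE} gives
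\[
\dot I+2I=2I-m^2\le Ce^{-9t/4}.
\]
At all other times the left-hand side is negative. Multiplying by $e^{2t}$ and integrating, we conclude that $I=O(e^{-2t})$. By \eqref{eq:flow},
\begin{equation}\label{eq:L2}
\int_t^\infty\|\dot z\|^2\le Ce^{-2t}.
\end{equation}

\emph{Decay of derivatives.} Let $\sH_z$ be the derivative of $\sM$ at $z$, let $\sG_z\xi=(d_B\xi,[\psi,\xi])$, and define $\sD_z$ as in \eqref{eq:D}. Gauge invariance of $\sL$ gives $\sG_z^*\sM(z)=0$. Together with the $t$-derivative of \eqref{eq:flow}, this shows that
\[
(\partial_t-\sD_z)(\dot z,0)=(\dot\rho,-\sG_z^*\rho).
\]
The operator on the left is elliptic on the cylinder. By \eqref{eq:quadratic}, its coefficients are uniformly bounded in every $C^k$ in suitable local trivializations. The right-hand side is negligible. Interior estimates and \eqref{eq:L2} now show that $\dot z$ and all its covariant derivatives on the cylinder are $O(e^{-t})$.

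\emph{Convergence.} Measure $C^k$ norms with a fixed connection over $S^2$. Integration in $t$ shows that $z(t)$ converges in $C^0$, with error $O(e^{-t})$. If $B(t)$ is bounded in $C^{k-1}$, then the covariant bounds give $\|\dot z\|_{C^k}=O(e^{-t})$, so $z(t)$ converges in $C^k$ with the same error. By induction this holds for all $k$, and the $t$-derivatives obey the same bounds. The limit is a smooth critical point of $\sL$, so we may identify it with $(B_\kappa,-\kappa/2)$ by an isomorphism independent of $t$.

Thus $b$ and $r\varphi$ are $O(e^{-t})$ on the cylinder, together with all derivatives. In the Euclidean metric, the norm of a one-form and each derivative acquire a factor $r^{-1}$. This gives \eqref{eq:main}.
\end{proof}

\section{Asymptotics of monopoles, Yang--Mills--Higgs pairs, and instantons}\label{sec:proofs}

We now combine Sections \ref{sec:massive} and \ref{sec:massless}.

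\subsection{Yang--Mills--Higgs pairs and monopoles}

\begin{proof}[Proof of Theorem \ref{thm:YMH}]
The conclusions are invariant under dilation. By Lemma \ref{lem:normal}(1), we may thus assume that $A+\Phi\,d\theta$ is in normal form. Put $\mu=\Theta_\infty$ and use the notation of Section \ref{subsec:massive}. Then $A=\bar A+a_0$, and $a_0$ decays exponentially with all its derivatives by Proposition \ref{prop:massive}.

On $P_H$, write $\Phi=\mu+\phi$, so that $|\phi|\to0$. The section $\mu$ is $\bar A$-parallel and central in $\fh$. Hence $d_{\bar A}\phi=d_{\bar A}\Phi$ and $[\phi,d_{\bar A}\phi]=[\Phi,d_{\bar A}\Phi]$. Replacing $A$ by $\bar A$ changes $F_A$, $d_A\Phi$, and the left-hand sides of \eqref{eq:YMH} by negligible terms, because all derivatives of $F_A$ and $\Phi$ are bounded. Therefore $(\bar A,\phi)$ is massless. Propositions \ref{prop:quadratic} and \ref{prop:limit} give the conclusions for $(\bar A,\Phi)$, with $\nu,\kappa\in\fh$. They persist when the negligible term $a_0$ is added.
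\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monopole}]
A monopole solves \eqref{eq:YMH}, so the preceding proof applies, and now $F_{\bar A}-*d_{\bar A}\phi$ is negligible as well. Proposition \ref{prop:rate} gives an integral $\kappa\in\fh$ and an identification of $P_H$ under which $\bar A-B_\kappa$ and $\varphi=\phi+\kappa/2r$ obey \eqref{eq:main}. Both take values in $\fh$, so they commute with $\mu$. Extending the structure group to $G$ and setting $b=\bar A-B_\kappa+a_0$ proves the existence assertions.

From \eqref{eq:main} and the exponential decay of $[\mu,b]$ we obtain
\begin{equation}\label{eq:dPhi}
d_A\Phi=\frac{\kappa}{2r^2}\,dr+O(r^{-3}).
\end{equation}
Hence the conjugacy class of $(\mu,\kappa)$ is the limit of that of $(\Phi,2r^2\nabla_{\partial_r}\Phi)$, which proves uniqueness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:energy}]
Finite energy implies the boundary conditions, by Theorem \ref{thm:monopole} and \eqref{eq:dPhi}. Conversely, the boundary conditions give $|F_A|=|d_A\Phi|=O(r^{-2})$, which is square integrable at infinity. The energy density is $|d_A\Phi|^2=\frac12\Delta|\Phi|^2$, so the energy equals
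\[
\lim_{R\to\infty}\int_{\{r=R\}}\langle\Phi,\nabla_{\partial_r}\Phi\rangle=2\pi\langle\mu,\kappa\rangle.\qedhere
\]
\end{proof}

\subsection{Instantons on ALF ends}

\begin{proof}[Proof of Theorem \ref{thm:ALF}]
An instanton is a Yang--Mills connection. By Lemma \ref{lem:normal}(2) and Proposition \ref{prop:massive}, we may write
\[
\bA=\pi^*\bar A+\Theta\eta+a,
\]
where $a$ is negligible and $(\bar A,\Theta)$ is a pair on $P_H$ with $\Theta\to\Theta_\infty$. Set $\mu=\ell\,\Theta_\infty$ and $\phi=V\Theta-\mu$, so that $|\phi|\to0$. We verify the hypotheses of Proposition \ref{prop:rate} for $(\bar A,\phi)$.

By \eqref{eq:Kronheimer} and because $\mu$ is parallel, $\tau:=F_{\bar A}-*d_{\bar A}\phi$ is negligible. The Bianchi identity gives
\[
d_{\bar A}^*d_{\bar A}\phi=*d_{\bar A}\tau,\qquad d_{\bar A}^*F_{\bar A}+[\phi,d_{\bar A}\phi]=*d_{\bar A}{*\tau}+*[\tau,\phi].
\]
These are negligible, since all covariant derivatives of $\phi$ are bounded. Next, $d_{\bar A}\Theta$ is a component of the curvature of $\pi^*\bar A+\Theta\eta$, so it lies in $L^2$. As $dV=O(r^{-2})$, both $d_{\bar A}\phi$ and $F_{\bar A}$ lie in $L^2$. Thus $(\bar A,\phi)$ is massless.

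Proposition \ref{prop:rate} now yields an integral $\kappa\in\fh$ such that
\[
\bA-\bA_{\mu,\kappa}=\pi^*b+V^{-1}\varphi\,\eta+a,
\]
where $b$ and $\varphi$ take values in $\fh$ and obey \eqref{eq:main}. This proves the first estimate. The curvatures differ by negligible terms, first derivatives of $b$ and $\varphi$, and the terms $V^{-1}[\mu-\kappa/2r,b]\wedge\eta$, $\varphi\,d(V^{-1}\eta)$, and expressions quadratic in $b$ and $\varphi$. Since $[\mu,b]=0$, each of these is $O(r^{-3})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB}
Michael F. Atiyah and Raoul Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A \textbf{308} (1983), 523--615.

\bibitem{BJ}
Olivier Biquard and Marcos Jardim, \emph{Asymptotic behaviour and the moduli space of doubly-periodic instantons}, J. Eur. Math. Soc. \textbf{3} (2001), 335--375.

\bibitem{BN}
Richard A. Brandt and Filippo Neri, \emph{Stability analysis for singular non-Abelian magnetic monopoles}, Nuclear Phys. B \textbf{161} (1979), 253--282.

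\bibitem{CN}
Benoit Charbonneau and \'Akos Nagy, \emph{On the construction of monopoles with arbitrary symmetry breaking}, preprint, 2022.

\bibitem{CLS}
Sergey A. Cherkis, Andr\'es Larra\'in-Hubach, and Mark Stern, \emph{Instantons on multi-Taub-NUT spaces I: Asymptotic form and index theorem}, J. Differential Geom. \textbf{119} (2021), 1--72.

\bibitem{Fadel}
Daniel Fadel, \emph{Asymptotics of finite energy monopoles on AC $3$-manifolds}, J. Geom. Anal. \textbf{33} (2023).

\bibitem{Feehan}
Paul M. N. Feehan, \emph{Optimal {\L}ojasiewicz--Simon inequalities and Morse--Bott Yang--Mills energy functions}, arXiv:1706.09349, version of November 2020.

\bibitem{GNO}
Peter Goddard, Jean Nuyts, and David Olive, \emph{Gauge theories and magnetic charge}, Nuclear Phys. B \textbf{125} (1977), 1--28.

\bibitem{HM}
Jacques Hurtubise and Michael K. Murray, \emph{On the construction of monopoles for the classical groups}, Comm. Math. Phys. \textbf{122} (1989), 35--89.

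\bibitem{JT}
Arthur Jaffe and Clifford H. Taubes, \emph{Vortices and monopoles}, Progress in Physics, vol.~2, Birkh\"auser, Boston, 1980.

\bibitem{Jarvis}
Stuart Jarvis, \emph{Euclidean monopoles and rational maps}, Proc. London Math. Soc. (3) \textbf{77} (1998), 170--192.

\bibitem{Kronheimer}
Peter B. Kronheimer, \emph{Monopoles and Taub-NUT metrics}, M.Sc. thesis, University of Oxford, 1985.

\bibitem{Mendizabal}
Jaime Mendizabal, \emph{A hyper-K\"ahler metric on the moduli spaces of monopoles with arbitrary symmetry breaking}, Ann. Global Anal. Geom. \textbf{66} (2024).

\bibitem{Mochizuki}
Takuro Mochizuki, \emph{Asymptotic behaviour and the Nahm transform of doubly periodic instantons with square integrable curvature}, Geom. Topol. \textbf{18} (2014), 2823--2949.

\bibitem{MY}
Takuro Mochizuki and Masaki Yoshino, \emph{Some characterizations of Dirac type singularity of monopoles}, Comm. Math. Phys. \textbf{356} (2017), 613--625.

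\bibitem{MMR}
John W. Morgan, Tomasz S. Mrowka, and Daniel Ruberman, \emph{The $L^2$-moduli space and a vanishing theorem for Donaldson polynomial invariants}, International Press, Cambridge, MA, 1994.

\bibitem{MS}
Michael K. Murray and Michael A. Singer, \emph{A note on monopole moduli spaces}, J. Math. Phys. \textbf{44} (2003), 3517--3531.

\bibitem{Rade}
Johan R\r{a}de, \emph{On the Yang--Mills heat equation in two and three dimensions}, J. Reine Angew. Math. \textbf{431} (1992), 123--163.

\bibitem{Simon}
Leon Simon, \emph{Asymptotics for a class of nonlinear evolution equations, with applications to geometric problems}, Ann. of Math. (2) \textbf{118} (1983), 525--571.

\bibitem{UhlLp}
Karen K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\bibitem{UhlRem}
Karen K. Uhlenbeck, \emph{Removable singularities in Yang--Mills fields}, Comm. Math. Phys. \textbf{83} (1982), 11--29.

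\bibitem{Wehrheim}
Katrin Wehrheim, \emph{Uhlenbeck compactness}, EMS Series of Lectures in Mathematics, European Mathematical Society, Z\"urich, 2004.

\end{thebibliography}

\end{document}
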